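\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thml}{Theorem}
\renewcommand{\thethml}{\Alph{thml}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\DeclareMathOperator{\dist}{dist}

\title[A short proof of typical periodic optimization]{A short proof of typical periodic optimization over an expanding circle map}
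\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short, self-contained proof of a theorem of Gao, Shen and Zhang: over a real analytic expanding circle map, a prevalent real analytic performance function is uniquely maximized by a periodic orbit. The proof does not use analyticity, and it applies to $C^2$ maps and $C^2$ performance functions.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $T$ be a continuous self-map of a compact metric space, and let $f$ be a continuous real function on that space, the \emph{performance function}. Put
$$\beta(f)=\max_\mu\int f\dif\mu,$$
where $\mu$ ranges over the $T$-invariant Borel probability measures. A measure attaining the maximum is \emph{maximizing}, and a measure carried by one periodic orbit is \emph{periodic}. Hunt and Ott \cite{HO96} predicted that, for chaotic $T$, almost every sufficiently regular $f$ has a periodic maximizing measure. Yuan and Hunt \cite{YH99} made the analogous conjecture for generic $f$. The survey \cite{Jen19} gives the history of these questions.

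Over expanding maps, the generic statement holds for H\"older, Lipschitz and $C^1$ functions \cite{Con16,HLMXZ}. On the probabilistic side, Bousch \cite{Bou00} settled the translates of the cosine over the doubling map. Bochi and Zhang \cite{BZ16} treated functions of very rapidly decaying variation on the full shift, and Hao, Koval and Li \cite{HKL26} recently treated Lipschitz functions on subshifts of finite type. For real analytic expanding circle maps and real analytic functions, the probabilistic statement is the main theorem of Gao, Shen and Zhang \cite[Theorem~C]{GSZ25}. To our knowledge, theirs has been the only proof.

The purpose of this paper is to give a simpler proof of that theorem, which is contained in Theorem~\ref{thm:main} below. A $C^1$ map $T$ of $\R/\Z$ is \emph{expanding} if $\min|(T^n)'|$ grows exponentially with $n$. We write $\cE^r$ for the expanding circle maps of class $C^r$ and $\cC^r$ for the real $C^r$ functions on $\R/\Z$, with $r=\omega$ in the analytic case. Let $S_nf=\sum_{j=0}^{n-1}f\circ T^j$. A point $x$ belongs to the \emph{Aubry set} $\Omega(f,T)$ if, for every $\eps>0$, one can find $n\ge1$ and $z\in T^{-n}(x)$ with
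$$\dist(z,x)<\eps\quad\text{and}\quad |S_nf(z)-n\beta(f)|<\eps .$$
Every maximizing measure is carried by this set \cite{CLT01}. For $\mathcal X\subset\cC^1$, let $\mathcal X_\#(T)$ consist of those $f\in\mathcal X$ whose Aubry set is a periodic orbit.

Since the proof needs only two derivatives, it has the following by-product.

\begin{thml}\label{thm:dense}
For $r=2,3,\dots,\infty$ and every $T\in\cE^r$, the set $\cC^r_\#(T)$ is dense in $\cC^r$.
\end{thml}

This set is also open \cite[Lemma~2.6]{GSZ25}, so the Yuan--Hunt conjecture holds for expanding circle maps in these topologies. In \cite{GSZ25} this was obtained for analytic $T$ and for generic $T$.

Recall from \cite{Chr72,HSY92} that a subset of a Banach space is \emph{shy} if it lies in a Borel set all of whose translates are null for some fixed, compactly supported probability measure. Complements of shy sets are \emph{prevalent}. Let $e_1,e_2,\dots$ be the list $1,\cos2\pi x,\sin2\pi x,\cos4\pi x,\dots$, and let $m_\infty$ be the product Lebesgue measure on $[0,1]^{\N}$, where $\N=\{1,2,\dots\}$.

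\begin{thml}\label{thm:main}
Let $T\in\cE^2$, and let $\cH\subset\cC^2$ be a Banach space that contains the trigonometric polynomials. Then $\cH_\#(T)$ is prevalent in $\cH$. In fact, let $\varphi_n=\eps_ne_n$, where $\eps_n>0$ are any numbers with $\sum_n\|\varphi_n\|_{\cH}<\infty$. Then for every $f\in\cH$,
$$f+\sum_{n=1}^\infty t_n\varphi_n\in\cH_\#(T)\quad\text{for $m_\infty$-almost every }(t_n)\in[0,1]^{\N}.$$
\end{thml}

Taking $T\in\cE^\omega$ and $\cH\subset\cC^\omega$ gives \cite[Theorem~C]{GSZ25}. As usual for a Banach space of functions, point evaluations on $\cH$ are understood to be continuous, so the inclusion $\cH\to\cC^2$ is continuous by the closed graph theorem. This convention is implicit in \cite{GSZ25}. Here, as there, it serves to make Fubini's theorem applicable.

\medskip
{\bf Outline of the proof.} A union of linear subspaces of codimension $k$ is shy if it has a Lipschitz parametrization by a space of dimension less than $k$. Lemma~\ref{lem:key} is a version of this remark, and we apply it three times. Suppose that $f$ has no periodic maximizing measure, and take a minimal set $K$ in the support of a maximizing measure. Each backward orbit in $K$ has a \emph{slope}, which is linear in $f$, and at most two slopes occur at any point.

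\begin{enumerate}
\item The set $K$ has dimension less than $1$. Hence, for typical $f$, only boundedly many backward orbits of a point share a slope. This forces $K$ to have dimension $0$.
\item With dimension $0$, the same argument shows that no two backward orbits of a point share a slope. Then a piecewise constant choice of inverse branch preserves $K$.
\item Such a choice makes $f$ satisfy a linear equation whose parameters are finitely many points of $K$. The equation is non-trivial because a certain number lies strictly between two consecutive integers. So $f$ is not typical.
\end{enumerate}

The plan of steps (2) and (3), transversality followed by an identity, is due to \cite{GSZ25}. It builds on Tsujii's transversality argument \cite{Tsu01}, which already compares many branches at once, and on Bousch's pre-Sturmian condition \cite{Bou00}; see also \cite{HJ07}. The savings are as follows. Step (1) replaces the zero entropy theorem of Gao and Shen \cite{GS24}, where analyticity entered. Working with a minimal set removes the need for Morris's prevalent uniqueness theorem \cite{Mor21}. Our equation in step (3) is linear, as it involves neither $\beta(f)$ nor a maximizing measure. We therefore never compare the maximizing sets of two different functions. The semi-continuity theory, the marked frames and the perturbation estimates of \cite{GSZ25} all become unnecessary. No result from ergodic optimization is assumed in the proofs.

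\medskip
Elementary tools are gathered in \S~\ref{sec:pre}. The set $K$ is studied in \S~\ref{sec:past}. Steps (1) and (2) occupy \S~\ref{sec:slopes}, and step (3) occupies \S~\ref{sec:final}.

\section{Preliminaries}\label{sec:pre}

From now on $T\in\cE^2$ is fixed, of degree $\pm d$. We move a fixed point of $T$ to $0$ by a rotation. This is harmless, since Theorem~\ref{thm:main} will follow from Theorem~\ref{thm:neg}, whose statement is invariant under rotations. The circle is regarded as $[0,1]$ with its endpoints identified. We write $|\cdot|$ for Lebesgue measure and $\dim$ for upper box dimension.

\subsection{Inverse branches and sub-actions}

The set $T^{-1}(0)$ cuts $[0,1]$ into $d$ closed intervals. Let $\tau_a$, $a\in\A=\{1,\dots,d\}$, be the inverse branches of $T$ that map $[0,1]$ onto them. For a word $w=a_1\dots a_n$, put
$$\tau_w=\tau_{a_n}\circ\dots\circ\tau_{a_1},\qquad I_w=\tau_w([0,1]),\qquad \kappa_w=\max|\tau_w'|.$$
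The empty word corresponds to the identity. There are $C_0\ge1$ and $\lambda>1$ such that
\begin{equation}\label{eqn:dist}
\kappa_w\le C_0\lambda^{-n},\qquad |\tau_w''|\le C_0|\tau_w'|,\qquad \kappa_w\le C_0\min|\tau_w'|.
\end{equation}
The first bound is expansion. The second holds because the chain rule writes $\tau_w''/\tau_w'$ as a sum of geometrically decaying terms. The third follows by integration.

Let $\bi|n$ be the prefix of length $n$ of a word $\bi$. For $\bi\in\A^{\N}$, $f\in\cC^1$ and $x\in[0,1]$, define the \emph{slope}
$$P_{\bi}f(x)=\sum_{n=1}^\infty(f\circ\tau_{\bi|n})'(x).$$
If $\bi$ and $\bj$ both begin with $w$, then summing geometric series with \eqref{eqn:dist} gives
\begin{equation}\label{eqn:lip}
|P_{\bi}f(x)|\le C\|f\|_{C^1},\qquad |P_{\bi}f(x)-P_{\bj}f(y)|\le C\|f\|_{C^2}\,(\kappa_w+|x-y|),
\end{equation}
where $C$ depends only on $T$, and $f\in\cC^2$ in the second bound.

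The next statement is the classical Ma\~n\'e lemma; see \cite{Bou00,CLT01}.

\begin{lem}\label{lem:mane}
Every $f\in\cC^1$ has a \emph{sub-action}, that is, a Lipschitz function $g$ on $\R/\Z$ with
$$R:=g\circ T-g-f+\beta(f)\ge0 .$$
\end{lem}

\begin{proof}
Let $g(x)=\sup\{S_nf(y)-n\beta(f):n\ge0,\ T^ny=x\}$. On $[0,1]$ this is the supremum of the functions $S_nf\circ\tau_w-n\beta(f)$, $w\in\A^n$, $n\ge 0$. They are uniformly Lipschitz by \eqref{eqn:dist}. Each is non-positive at a fixed point of $\tau_w$, where it is a sum of $f-\beta(f)$ along a closed orbit. So $g$ is finite and Lipschitz, and $R\ge0$ follows from its definition.
\end{proof}

\subsection{Shyness and prevalence}

A \emph{probe} for a Borel set $S\subset\cC^2$ is a finite-dimensional space $E$ of trigonometric polynomials such that $\{\varphi\in E:f+\varphi\in S\}$ is Lebesgue null in $E$ for every $f\in\cC^2$. A subset of $\cC^2$ is \emph{negligible} if it is covered by countably many Borel sets that have probes.

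The following lemma is of a kind familiar from embedding theory \cite{SYC91}.

\begin{lem}\label{lem:key}
Let $k\in\N$, $0<\alpha\le1$, and let $(Z,\rho)$ be a compact metric space with $\dim Z<k\alpha$. Let $L_z:\cC^1\to\R^k$, $z\in Z$, be bounded linear maps such that, for some constant $C_1$,
$$|L_zf-L_{z'}f|\le C_1\|f\|_{C^2}\,\rho(z,z')^\alpha\quad\text{for all }f\in\cC^2,\ z,z'\in Z.$$
Then the set of $f\in\cC^2$ that lie in the kernel of some surjective $L_z$ is negligible.
\end{lem}

\begin{proof}
Trigonometric polynomials are dense in $\cC^1$. So a surjective $L_z$ is invertible on the span $E$ of some $k$ of the functions $e_n$. Fix such an $E$ and $j\in\N$; there are countably many choices. The set $Z'=\{z:|\det(L_z|_E)|\ge1/j\}$ is compact, so $S=\cC^2\cap\bigcup_{z\in Z'}\ker L_z$ is closed in $\cC^2$. For any $f\in\cC^2$, the set $\{\varphi\in E:f+\varphi\in S\}$ is the image of $Z'$ under the $\alpha$-H\"older map
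$$z\mapsto-(L_z|_E)^{-1}L_zf .$$
It therefore has dimension less than $k$, and $E$ is a probe for $S$.
\end{proof}

Our parameter spaces $Z$ are products of the following sets. For $0<s<1$, call a non-empty set $\cA\subset\A^N$ \emph{$s$-thin} if $\sum_{w\in\cA}\kappa_w^s<1$. Let $\Sigma_\cA\subset\A^\N$ consist of the concatenations $w_1w_2\dots$ of blocks from $\cA$. Give it the metric in which two sequences with exactly $n$ common initial blocks $w_1,\dots,w_n$ are at distance $\kappa_{w_1}\cdots\kappa_{w_n}$. Let $X_\cA\subset[0,1]$ be the image of $\Sigma_\cA$ under the $1$-Lipschitz map
$$w_1w_2\ldots\mapsto\lim_{n\to\infty}\tau_{w_1}\circ\dots\circ\tau_{w_n}(0).$$
Both sets are compact, and
\begin{equation}\label{eqn:dim}
\dim X_\cA\le\dim\Sigma_\cA\le s .
\end{equation}
Indeed, given $0<\delta<1$, cut each sequence at the first $n$ with $\kappa_{w_1}\cdots\kappa_{w_n}\le\delta$. This partitions $\Sigma_\cA$ into cylinders of diameter at most $\delta$. For the Bernoulli measure with weights proportional to $\kappa_w^s$, each has mass at least $(\delta\min_\cA\kappa_w)^s$. So there are $O(\delta^{-s})$ of them.

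\subsection{The Aubry set}

It will suffice to find one periodic maximizing measure. The argument for this is taken from \cite{CLT01} and \cite[Theorem~2.4]{GSZ25}.

\begin{prop}\label{prop:aubry}
The functions in $\cC^2\setminus\cC^2_\#(T)$ that have a periodic maximizing measure form a negligible set.
\end{prop}

\begin{proof}
Fix one of the countably many periodic orbits $O$. Let $\cM\subset\cC^2$ be the closed set of functions maximized by the invariant measure on $O$, and let $\psi(x)=-\prod_{p\in O}\sin^2\pi(x-p)$. Take $f\in\cM$, with $g$ and $R$ as in Lemma~\ref{lem:mane}, and take $t>0$. Then $h=f+t\psi\in\cM$ and $\beta(h)=\beta(f)$. The function $R_h=R-t\psi$ is non-negative, and positive off $O$.

If $x\in\Omega(h,T)$ and $\eps,n,z$ are as in the definition of the Aubry set, then
$$R_h(z)\le S_nR_h(z)\le|g(x)-g(z)|+\eps .$$
Letting $\eps\to0$ gives $R_h(x)=0$, so $x\in O$. Also $O\subset\Omega(h,T)$, as one sees by taking $z=x$. Thus $h\in\cC^2_\#(T)$.

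It follows that $\cM\setminus\cC^2_\#(T)$ lies in the Borel set $\cM\setminus\bigcup_{j\in\N}(\cM+\psi/j)$. This set meets each line parallel to $\psi$ at most once, so $\R\psi$ is a probe for it.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dense}}

Given $f\in\cC^r$, apply Theorem~\ref{thm:main} with $\cH=\cC^2$ and $\eps_n=\delta2^{-n}$. The perturbations $\sum_nt_n\varphi_n$ are smooth, and they tend to $0$ in $\cC^\infty$, uniformly in $(t_n)$, as $\delta\to0$. \qed

\section{Pasts, slopes and selectors}\label{sec:past}

In this section $f\in\cC^2$ has no periodic maximizing measure. Choose a sub-action $g$ and a minimal set $K=K_f$ inside the support of a maximizing measure $\mu$. Since $R\ge0$ and $\int R\dif\mu=0$, we have
\begin{equation}\label{eqn:cob}
f=g\circ T-g+\beta(f)\quad\text{on }K.
\end{equation}
A periodic orbit in $K$ would thus carry a maximizing measure, so there is none. Hence $K\subset(0,1)$. By minimality $T(K)=K$ and every point of $K$ is recurrent, so no point of $K$ is isolated.

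A \emph{past} of $x\in K$ is a word $\bi\in\A^\N$ with $\tau_{\bi|n}(x)\in K$ for all $n$. Its slope is $P_\bi f(x)$. The pairs $(x,\bi)$ of this kind form a compact set. Since $T(K)=K$, if $w$ is a finite word and $\tau_w(x)\in K$, then $x\in K$ and $w$ extends to a past of $x$.

The first assertion below is the argument of \cite[Proposition~3.5]{GSZ25}, and \eqref{eqn:support} comes from \cite{GS24}.

\begin{lem}\label{lem:slopes}
Let $x\in K$.
\begin{enumerate}
\item[(i)] Suppose that $x_n\in K$ has a past $\bi^n$, and that $(x_n,\bi^n)\to(x,\bi)$. If $x_n>x$ for all $n$, then $\bi$ has the largest slope among the pasts of $x$. If $x_n<x$ for all $n$, it has the smallest.
\item[(ii)] The pasts of $x$ have at most two different slopes.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\bj$ be a past of $x$. For $y\in[0,1]$, the inequality $R\ge0$ gives
$$g(y)\ge g(\tau_{\bj|n}(y))+\sum_{m=1}^nf(\tau_{\bj|m}(y))-n\beta(f),$$
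with equality at $y=x$. Subtracting and letting $n\to\infty$, we get
\begin{equation}\label{eqn:support}
g(y)-g(x)\ge\int_x^yP_\bj f .
\end{equation}
Using this at both $x$ and $x_n$ yields
$$\int_x^{x_n}P_\bj f\le g(x_n)-g(x)\le\int_x^{x_n}P_{\bi^n}f .$$
Divide by $x_n-x$ and pass to the limit with \eqref{eqn:lip}. This proves (i).

For (ii), let $\bi$ be any past of $x$. The point $\tau_{\bi|n}(x)$ is interior to $I_{\bi|n}$ and is not isolated in $K$. So some $x_n\in K$ with $0<|x_n-x|<1/n$ has a past beginning with $\bi|n$. Along a subsequence the $x_n$ lie on one side of $x$. By (i), the slope of $\bi$ is the largest or the smallest.
\end{proof}

The next notion is a variant of the pre-image selectors of \cite{HJ07}. It takes the place of the Sturmian-like property of \cite{GSZ25}; see \cite{Bro26} for a comparison of those two.

\begin{defn}
The \emph{selector} with \emph{cut points} $c_1,\dots,c_p\in[0,1]$ and letters $b_0,\dots,b_p\in\A$ is the map $\sigma:[0,1]\to[0,1]$ given by
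$$\sigma(x)=\tau_{b(x)}(x),\qquad b(x)=b_{\#\{j\,:\,c_j\le x\}}.$$
It is a \emph{selector for $K$} if its cut points lie in $K$ and it maps all other points of $K$ into $K$.
\end{defn}

\begin{prop}\label{prop:selector}
If different pasts of the same point always have different slopes, then there is a selector for $K$.
\end{prop}

\begin{proof}
Call an interval $J$ \emph{good} if $\tau_a(J\cap K)\subset K$ for some $a\in\A$. Given $c\in K$, let $a$ be the first letter of its unique past of largest slope. If $\tau_a(x_n)\notin K$ for some $x_n\in K$ decreasing to $c$, then a limit of pasts of the $x_n$ would contradict Lemma~\ref{lem:slopes}(i). So $(c,c+\eps)$ is good for small $\eps$, and likewise $(c-\eps,c)$. For $c\notin K$ the same holds trivially.

By compactness, some finite set cuts $[0,1]$ into good intervals. Replace each point of this set that is not in $K$ by its nearest neighbors in $K$, one on each side where there is one. Each of the new intervals misses $K$ or lies in an old one, so it is good.
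\end{proof}

Finally we estimate the size of $K$. Let $\cL_N$ be the set of $w\in\A^N$ such that $I_w$ meets $K$. If $\cL_N$ is thin, then reading orbits in blocks of length $N$ shows that
\begin{equation}\label{eqn:cover}
K\subset X_{\cL_N},\qquad\text{and all pasts of points of $K$ lie in }\Sigma_{\cL_N}.
\end{equation}

\begin{lem}\label{lem:thin}
\begin{enumerate}
\item[(i)] We have $|K|=0$, and some $\cL_N$ is $s$-thin for some $s<1$.
\item[(ii)] If there is $q$ such that each point of $K$ has at most $q$ pasts, then for every $s\in(0,1)$ some $\cL_N$ is $s$-thin.
\end{enumerate}
\end{lem}

\begin{proof}
(i). Choose $\eps>0$ with $[0,\eps]\cap K=\emptyset$. Each interval $\tau_w([0,\eps])$ misses $K$, and by \eqref{eqn:dist} it has length at least $\eps|I_w|/C_0$. Hence
$$|K|\le(1-\eps/C_0)\sum_{w\in\cL_N}|I_w| .$$
The sum tends to $|K|$ as $N\to\infty$, so $|K|=0$. Since $\kappa_w\le C_0|I_w|$, we get $\sum_{\cL_N}\kappa_w<1$ for large $N$. For such an $N$, any $s$ close enough to $1$ will do.

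(ii). Fix $n$ with $q<\lambda^{sn}$. For each $x\in[0,1]$, at most $q$ words $w\in\A^n$ satisfy $\tau_w(x)\in K$. As $K$ is closed, $x$ has a neighborhood $U$ such that at most $q$ of the sets $\tau_w(U)$ meet $K$. For large $N$, each $I_v$ with $v\in\A^N$ lies in such a neighborhood. Now $I_{vw}=\tau_w(I_v)$, and $vw\in\cL_{N+n}$ implies $v\in\cL_N$. So $\#\cL_{N+n}\le q\,\#\cL_N$ for large $N$, and therefore
$$\sum_{w\in\cL_N}\kappa_w^s=O(q^{N/n}\lambda^{-sN})\to0 .\qedhere$$
\end{proof}

\section{Shyness of coinciding slopes}\label{sec:slopes}

This section carries out steps (1) and (2) of the outline.

\begin{thm}\label{thm:typical}
Outside a negligible set, every $f\in\cC^2$ without a periodic maximizing measure has these two properties:
\begin{itemize}
\item for every $s\in(0,1)$, some $\cL_N$ is $s$-thin;
\item there is a selector for $K_f$.
\end{itemize}
\end{thm}

Both come from one lemma.

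\begin{lem}\label{lem:tie}
Let $\cA$ be $s$-thin, and let $k\in\N$ satisfy $(k+2)s<k$. The set of $f\in\cC^2$ such that
$$P_{\bi^0}f(x)=P_{\bi^1}f(x)=\dots=P_{\bi^k}f(x)$$
for some non-periodic $x\in X_\cA$ and some distinct $\bi^0,\dots,\bi^k\in\Sigma_\cA$ is negligible.
\end{lem}

\begin{proof}
For $z=(x,\bi^0,\dots,\bi^k)$ in $Z=X_\cA\times\Sigma_\cA^{k+1}$, let
$$L_z\varphi=\big(P_{\bi^j}\varphi(x)-P_{\bi^0}\varphi(x)\big)_{j=1}^k .$$
By \eqref{eqn:dim} we have $\dim Z<k$. By \eqref{eqn:lip} and $\kappa_{w_1\dots w_n}\le\kappa_{w_1}\cdots\kappa_{w_n}$, Lemma~\ref{lem:key} applies with $\alpha=1$. It remains to see that $L_z$ is surjective when $x$ is non-periodic and the $\bi^j$ are distinct.

Suppose that $\sum_{j=0}^k\gamma_jP_{\bi^j}\varphi(x)=0$ for all $\varphi\in\cC^1$. This says that $\int\varphi'\dif\nu=0$ for the finite signed measure
$$\nu=\sum_{j=0}^k\gamma_j\sum_{n=1}^\infty\tau_{\bi^j|n}'(x)\,\delta_{\tau_{\bi^j|n}(x)} .$$
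So $\nu$ is a multiple of Lebesgue measure. Being purely atomic, it is zero. Since $x$ is not periodic, different finite words $w$ give different points $\tau_w(x)$. Take $n$ so large that the prefixes $\bi^j|n$ are distinct. The mass of $\nu$ at $\tau_{\bi^j|n}(x)$ is then $\gamma_j\tau'_{\bi^j|n}(x)$, so every $\gamma_j$ is $0$. The $k+1$ slopes are thus linearly independent functionals, and $L_z$ is surjective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:typical}]
Discard the sets of Lemma~\ref{lem:tie} for all the countably many pairs $(\cA,k)$ to which it applies. Let $f$ be a remaining function without a periodic maximizing measure.

Take $N$ and $s<1$ from Lemma~\ref{lem:thin}(i), and then $k$ with $(k+2)s<k$. By \eqref{eqn:cover}, at most $k$ pasts of a point of $K_f$ share a slope. By Lemma~\ref{lem:slopes}(ii), each point has at most $2k$ pasts. The first property now follows from Lemma~\ref{lem:thin}(ii).

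We may therefore repeat the argument with $s=1/4$ and $k=1$. It shows that different pasts of a point have different slopes. The second property follows from Proposition~\ref{prop:selector}.
\end{proof}

\section{Shyness of non-periodic maximization}\label{sec:final}

We now prove the following statement, in which $\cH$ plays no part.

\begin{thm}\label{thm:neg}
The set $\cC^2\setminus\cC^2_\#(T)$ is negligible.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The map $\Phi(t)=\sum_nt_n\varphi_n$ is continuous from $[0,1]^\N$ to $\cH$, and hence to $\cC^2$. Let $S\subset\cC^2$ be a Borel set with a probe $E$. For large $n$, the span of $\varphi_1,\dots,\varphi_n$ contains $E$, so it is also a probe for $S$ by Fubini's theorem. Fixing $t_{n+1},t_{n+2},\dots$ and using Fubini's theorem again, we see that the Borel set $\{t:f+\Phi(t)\in S\}$ is $m_\infty$-null for every $f\in\cH$. By Theorem~\ref{thm:neg}, countably many such $S$ cover $\cH\setminus\cH_\#(T)$. This proves the almost sure statement, and the measure $\Phi_*m_\infty$ shows that $\cH\setminus\cH_\#(T)$ is shy.
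\end{proof}

\subsection{The identity}

A selector $\sigma$ assigns to each $x\in[0,1]$ the word $\bi(x)=b(x)\,b(\sigma x)\,b(\sigma^2x)\dots$, for which $\tau_{\bi(x)|n}(x)=\sigma^nx$. For $\varphi\in\cC^1$, $m\in\N$ and $x,y\in[0,1]$, put
$$Q_\sigma\varphi(x)=P_{\bi(x)}\varphi(x),\qquad
\ell^\sigma_{m,x,y}(\varphi)=\frac1m\Big(S_m\varphi(x)-\int_x^yQ_\sigma\varphi\Big).$$
By \eqref{eqn:lip}, $\ell^\sigma_{m,x,y}$ is a bounded linear functional on $\cC^1$.

\begin{prop}\label{prop:identity}
Let $f$ and $K$ be as in \S~\ref{sec:past}, and let $\sigma$ be a selector for $K$. There are $x,y,y'\in K$ and $m,m'\in\N$ such that the functional $\ell^\sigma_{m,x,y}-\ell^\sigma_{m',x,y'}$ vanishes at $f$ but is not identically zero.
\end{prop}

\begin{proof}
A \emph{gap} is an interval $(u,v)$ that misses $K$ and has both endpoints in $K$. Only finitely many gaps have a cut point as an endpoint. Choose $\eta>0$ such that all of these have length at least $C_0\eta$.

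Let $(u,v)$ be a gap shorter than $\eta$. We claim that, for each $n$, the map $\sigma^n$ agrees on $[u,v]$ with a single branch $\tau_w$ and takes $(u,v)$ onto a gap. Suppose this holds for $n$. The image gap is shorter than $C_0\eta$, so its closure contains no cut point. Thus $\sigma$ is a single branch on that closure and sends the endpoints into $K$. It sends the interior outside $K$, because $T(K)=K$. The claim follows by induction. Integrating term by term, we obtain
\begin{equation}\label{eqn:gap}
\int_u^vQ_\sigma\varphi=\sum_{n=1}^\infty\big(\varphi(\sigma^nv)-\varphi(\sigma^nu)\big)\quad\text{for all }\varphi\in\cC^1,
\end{equation}
where all the points $\sigma^nu,\sigma^nv$ lie in $K$.

For $\varphi=f$, the series telescopes to $g(v)-g(u)$ by \eqref{eqn:cob}. Since $|K|=0$ and $g$ is Lipschitz, summing over gaps gives $\int_x^yQ_\sigma f=g(y)-g(x)$ for all $x,y\in K$ with $|x-y|<\eta$. Using \eqref{eqn:cob} once more, we conclude that
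\begin{equation}\label{eqn:beta}
\ell^\sigma_{m,x,y}(f)=\beta(f)\quad\text{whenever }x\in K,\ y=T^mx,\ |x-y|<\eta .
\end{equation}

Fix such $x,m,y$, which exist by recurrence. As $x$ is not periodic and $K$ is nowhere dense, there is an interval $J\ni x$, with endpoints outside $K$, such that
$$T^j(J)\cap J=\emptyset\quad\text{for }1\le j\le m .$$
Let $\varphi\in\cC^1$ agree on $K$ with the indicator function of $J$. Every term in \eqref{eqn:gap} is then an integer. Summing over the gaps between $x$ and $y$ shows that
$$m\,\ell^\sigma_{m,x,y}(\varphi)\in\Z .$$

Every term in \eqref{eqn:gap} vanishes if, moreover, $v-u<\eta':=\dist(\partial J,K)/C_0$. Choose a second return $y'=T^{m'}x\in J$ with $|x-y'|<\min(\eta,\eta')$. Then $\int_x^{y'}Q_\sigma\varphi=0$, so $\ell^\sigma_{m',x,y'}(\varphi)$ is the proportion of times $0\le j<m'$ with $T^jx\in J$. The orbit is in $J$ at times $0$ and $m'$, and its visits to $J$ are more than $m$ steps apart. Hence
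$$0<m\,\ell^\sigma_{m',x,y'}(\varphi)<1 .$$
So the two functionals differ at $\varphi$, while by \eqref{eqn:beta} they agree at $f$.
\end{proof}

\subsection{The parameter count}

Let $\Lambda=\max|T'|\ge2$ and $\alpha=\log\lambda/\log(\Lambda\lambda)\in(0,1)$.

\begin{lem}\label{lem:holder}
Let $\sigma,\tilde\sigma$ be selectors with the same letters $b_0,\dots,b_p$, whose cut points satisfy $|c_j-\tilde c_j|\le\delta$ for all $j$, where $0<\delta\le1$. There is a constant $C_p$, depending only on $T$ and $p$, such that
$$\int_0^1|Q_\sigma\varphi-Q_{\tilde\sigma}\varphi|\le C_p\|\varphi\|_{C^2}\,\delta^\alpha\quad\text{for all }\varphi\in\cC^2 .$$
\end{lem}

\begin{proof}
The two selectors use the same letter outside a union $D$ of $p$ intervals of length at most $\delta$. If the words they assign to $x$ differ within the first $n$ letters, then $\sigma^jx\in D$ for some $0\le j<n$. Such $x$ lie in $\bigcup_{j<n}T^j(D)$, which has measure at most $p\delta\Lambda^n$. By \eqref{eqn:dist} and \eqref{eqn:lip}, the integral is at most a constant times $\|\varphi\|_{C^2}(p\delta\Lambda^n+\lambda^{-n})$. Choose $n\ge0$ with $(\Lambda\lambda)^{-n-1}<\delta\le(\Lambda\lambda)^{-n}$. Then $\delta\Lambda^n\le\lambda^{-n}\le\lambda\delta^\alpha$.
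\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:neg}]
Fix $p$, letters $b_0,\dots,b_p$, integers $m,m'\in\N$, and a set $\cA$ that is $s$-thin for some $s<\alpha/(p+3)$. There are countably many such data. For $z=(c_1,\dots,c_p,x,y,y')$ in $Z=X_\cA^{p+3}$, let $\sigma$ be the selector with these cut points and letters, and put
$$L_z=\ell^\sigma_{m,x,y}-\ell^\sigma_{m',x,y'} .$$
For $\varphi\in\cC^2$, the number $L_z\varphi$ is Lipschitz in $x,y,y'$ and, by Lemma~\ref{lem:holder}, $\alpha$-H\"older in the cut points. The constants are $O(\|\varphi\|_{C^2})$, uniformly on $Z$. Also $\dim Z<\alpha$ by \eqref{eqn:dim}. By Lemma~\ref{lem:key} with $k=1$, the functions annihilated by some non-zero $L_z$ form a negligible set. Let $\mathcal N$ be the union of these sets over all the data.

Suppose that $f$ has no periodic maximizing measure and has the two properties in Theorem~\ref{thm:typical}. Take a selector for $K_f$, with $p$ cut points, and then an $s$-thin $\cL_N$ with $s<\alpha/(p+3)$. Since $K_f\subset X_{\cL_N}$, Proposition~\ref{prop:identity} shows that $f\in\mathcal N$. Hence the functions without a periodic maximizing measure form a negligible set. The other functions in $\cC^2\setminus\cC^2_\#(T)$ form a negligible set by Proposition~\ref{prop:aubry}.
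\end{proof}

\begin{thebibliography}{99}

\bibitem{BZ16} J.~Bochi and Y.~Zhang, \emph{Ergodic optimization of prevalent super-continuous functions}, Int. Math. Res. Not. (2016), 5988--6017.

\bibitem{Bou00} T.~Bousch, \emph{Le poisson n'a pas d'ar\^etes}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{36} (2000), 489--508.

\bibitem{Bro26} M.~Brown, \emph{Expanding maps on flowers, interval exchange transformations, and ergodic optimization}, arXiv:2605.06962.

\bibitem{Chr72} J.~P.~R. Christensen, \emph{On sets of Haar measure zero in abelian Polish groups}, Israel J. Math. \textbf{13} (1972), 255--260.

\bibitem{Con16} G.~Contreras, \emph{Ground states are generically a periodic orbit}, Invent. Math. \textbf{205} (2016), 383--412.

\bibitem{CLT01} G.~Contreras, A.~O. Lopes and Ph.~Thieullen, \emph{Lyapunov minimizing measures for expanding maps of the circle}, Ergodic Theory Dynam. Systems \textbf{21} (2001), 1379--1409.

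\bibitem{GS24} R.~Gao and W.~Shen, \emph{Low complexity of optimizing measures over an expanding circle map}, arXiv:2206.05467.

\bibitem{GSZ25} R.~Gao, W.~Shen and R.~Zhang, \emph{Typicality of periodic optimization over an expanding circle map}, arXiv:2501.10949.

\bibitem{HKL26} Z.~Hao, I.~Koval and Z.~Li, \emph{Prevalence of the periodicity of maximizing measures}, arXiv:2611.34744.

\bibitem{HJ07} E.~Harriss and O.~Jenkinson, \emph{Flattening functions on flowers}, Ergodic Theory Dynam. Systems \textbf{27} (2007), 1865--1886.

\bibitem{HLMXZ} W.~Huang, Z.~Lian, X.~Ma, L.~Xu and Y.~Zhang, \emph{Ergodic optimization theory for a class of typical maps}, arXiv:1904.01915.

\bibitem{HO96} B.~R. Hunt and E.~Ott, \emph{Optimal periodic orbits of chaotic systems}, Phys. Rev. Lett. \textbf{76} (1996), 2254--2257.

\bibitem{HSY92} B.~R. Hunt, T.~Sauer and J.~A. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. \textbf{27} (1992), 217--238.

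\bibitem{Jen19} O.~Jenkinson, \emph{Ergodic optimization in dynamical systems}, Ergodic Theory Dynam. Systems \textbf{39} (2019), 2593--2618.

\bibitem{Mor21} I.~D. Morris, \emph{Prevalent uniqueness in ergodic optimisation}, Proc. Amer. Math. Soc. \textbf{149} (2021), 1631--1639.

\bibitem{SYC91} T.~Sauer, J.~A. Yorke and M.~Casdagli, \emph{Embedology}, J. Statist. Phys. \textbf{65} (1991), 579--616.

\bibitem{Tsu01} M.~Tsujii, \emph{Fat solenoidal attractors}, Nonlinearity \textbf{14} (2001), 1011--1027.

\bibitem{YH99} G.~Yuan and B.~R. Hunt, \emph{Optimal orbits of hyperbolic systems}, Nonlinearity \textbf{12} (1999), 1207--1224.

\end{thebibliography}

\end{document}
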